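\documentclass[12pt,a4paper,reqno]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}
\usepackage[british]{babel}

\numberwithin{equation}{section}

\theoremstyle{plain}
  \newtheorem{theorem}{Theorem}[section]
  \newtheorem{proposition}[theorem]{Proposition}
  \newtheorem{lemma}[theorem]{Lemma}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newcommand\E{\mathbb{E}}
\newcommand\PP{\mathbb{P}}
\newcommand\HH{\mathbb{H}}
\newcommand\N{\mathbb{N}}
\newcommand\Z{\mathbb{Z}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\T{\mathbb{T}}
\newcommand\D{\mathcal{D}}
\newcommand\F{\mathcal{F}}
\newcommand\n{\mathbf{n}}
\newcommand\eps{\varepsilon}
\newcommand\ed{\operatorname{ed}}

\begin{document}
\title{Three consecutive power residues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be odd. We prove that every large prime has three consecutive
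$k$th power residues below a bound that depends only on $k$.
This was known for $k=3$, by a computer proof from 1962, and it decides the
remaining cases of a problem of D.~H. and E.~Lehmer.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $k,m\geq2$ be integers.
By a theorem of Brauer \cite{brauer}, every sufficiently large prime $p$
has $m$ consecutive $k$th power residues.
Write $r(k,m,p)$ for the least positive integer at which such a run starts,
and put
$$\Lambda(k,m)=\limsup_{p\to\infty} r(k,m,p).$$
This quantity was introduced by D.~H. and E.~Lehmer \cite{LL}, and the basic
problem is to decide when it is finite. We prove the following.

\begin{theorem}\label{thm:main}
If $k$ is odd, then $\Lambda(k,3)$ is finite.
\end{theorem}

The Lehmers showed that $\Lambda(k,3)=\infty$ for even $k$.
Graham \cite{graham} showed that $\Lambda(k,m)=\infty$ for $m\geq4$, and
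Hildebrand \cite{hildebrand} that $\Lambda(k,2)$ is always finite.
For triples and odd $k$, the only known case was $\Lambda(3,3)=23532$, found
with a computer by Lehmer, Lehmer, Mills and Selfridge \cite{LLMS}; the
general question is recorded in \cite{EG} and \cite{dietzel}.
Thus $\Lambda(k,m)$ is finite precisely when $m=2$, or when $m=3$ and $k$ is
odd.

Theorem \ref{thm:main} is a case of a local--global principle that applies
to all triples and all exponents.

\begin{theorem}\label{thm:local-global}
Let $k\geq2$ and let $0=h_0<h_1<h_2$ be integers.
The following are equivalent.
\begin{enumerate}
\item Every subgroup $A\leq\QQ_{>0}^\times$ of finite index that contains
all $k$th powers contains $n+h_0$, $n+h_1$, $n+h_2$ for infinitely many
$n\in\N$.
\item For every prime $p$ there is $n\in\Z_p$ such that $n+h_0$, $n+h_1$,
$n+h_2$ are non-zero $k$th powers in $\QQ_p$.
\end{enumerate}
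\end{theorem}

That (1) implies (2) is seen on taking
$A=\QQ_{>0}^\times\cap\QQ_p^{\times k}$.
For odd $k$ and the shifts $0,1,2$, condition (2) holds with $n=p^{jk}-1$
and $j$ large.
Suppose now that $r(k,3,p)\to\infty$ along a sequence of primes.
The $k$th power residues modulo $p$ form the kernel of a character of order
dividing $k$.
Along a subsequence these characters converge pointwise on $\N$ to a
completely multiplicative function $f$ with $f^k=1$, and the kernel of $f$
contains no three consecutive integers.
Hence Theorem \ref{thm:local-global} implies Theorem \ref{thm:main}.
The argument gives no explicit bound for $\Lambda(k,3)$.

Call a completely multiplicative function $f$ of finite order
\emph{pretentious} if there is a Dirichlet character $\chi$ such that
$\sum_{p:f(p)\neq\chi(p)}1/p<\infty$.
The analytic part of the proof is the next estimate, in which
$e(t)=e^{2\pi it}$.

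\begin{theorem}\label{thm:fourier}
Let $f$ be completely multiplicative, of finite order and not pretentious,
and let $\nu>0$. Then, uniformly for integers $H$ with
$(\log X)^\nu\leq H\leq\log X$,
$$\sum_{X<x\leq2X}\ \sup_{\alpha\in\R}
  \Big|\sum_{x<n\leq x+H}f(n)e(\alpha n)\Big|=o(HX).$$
\end{theorem}

Estimates of this kind were proved for $H\geq X^\eps$ by Matom\"aki,
Radziwi{\l}{\l} and Tao \cite{MRT2}.
After several improvements, Pilatte \cite{pilatte} reached
$H\geq\exp((\log X)^{2/5+\eps})$, while Walsh \cite{walsh2} reached
$H\geq(\log X)^K$ under the generalised Riemann hypothesis, with $K$
depending on the saving required.
That intervals of length $(\log X)^\nu$ suffice for applications to
correlations was shown, for the Liouville function, in
\cite[Proposition 1.7]{MRTTZ}.
A recent preprint of Vojdanovski \cite{voj} concerns Chowla correlations of
all orders; we have not seen it and make no use of it.

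In \S\ref{s:reduction} we deduce Theorem \ref{thm:local-global} from
Theorem \ref{thm:fourier}, using Tao's entropy decrement argument \cite{tao}
and two theorems of Tao and Ter\"av\"ainen.
The proof of Theorem \ref{thm:fourier} has two parts, which are put together
in \S\ref{s:fourier}.
The first, in \S\ref{s:inverse}, is an inverse theorem for frequencies that
are related through primes of size $(\log X)^K$.
Its strategy of lifting all frequencies by a single prime is due to Walsh
\cite{walsh1,walsh2} and was developed further in \cite{pilatte}.
We give a full proof, because we need $K$ to be an absolute constant.
These primes are larger than $H$, so the inverse theorem does not apply
directly.
The second part, in \S\ref{s:lengthen}, overcomes this by moving a
correlation to longer intervals.
It takes the place of raising a short Dirichlet polynomial to a power in the
work of Matom\"aki and Radziwi{\l}{\l} \cite{MR}.

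We rely on one recent preprint, namely OpenAI's zero-free half-plane
\cite[Theorem 1.1]{openai}, which is also used in \cite{walsh3}:
\begin{equation}\label{eq:zero-free}
\begin{gathered}
\text{there is an absolute constant $\vartheta\in[\tfrac12,1)$ such that no}\\
\text{Dirichlet $L$-function vanishes in $\operatorname{Re}s>\vartheta$.}
\end{gathered}
\end{equation}
It enters only through Lemma \ref{lem:mixing}.

Throughout, $p\sim P$ means that $p$ is a prime in $(P,2P]$, and
$\|\cdot\|$ is the distance to $0$ in $\T=\R/\Z$.
Implied constants may depend on all quantities described as fixed.

\section{Reduction to exponential sums}\label{s:reduction}
Fix $k$, the shifts $h_i$ and a subgroup $A$ as in
Theorem \ref{thm:local-global}, and assume condition (2).
Let $\F$ be the group of characters of $\QQ_{>0}^\times/A$, viewed as
functions on $\N$. Its pretentious members form a subgroup $\F_0$.

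\begin{lemma}\label{lem:pretentious}
The set $\mathcal N$ of all $n\in\N$ such that $f(n+h_i)=1$ for every
$f\in\F_0$ and $i=0,1,2$ has positive lower density.
\end{lemma}
\begin{proof}
Choose a Dirichlet character $\chi_f$ for each $f\in\F_0$ as in the
definition, and let $\mathcal E$ be the set of primes at which some $f$
differs from $\chi_f$.
Every reduced residue class contains a prime outside $\mathcal E$, so
$\chi_f^k$ is principal.
Take $y$ larger than all the moduli and such that
$\sum_{p\in\mathcal E,\,p>y}1/p<1/6$.
By (2) there is a residue class, to a modulus $q$ composed of primes
$p\leq y$, on which each $n+h_i$ is a $k$th power in $\QQ_p$ for all
$p\leq y$.
For such $n$ write $n+h_i=u_i^kv_i$, where $u_i$ is composed of primes
$p\leq y$ and $v_i$ of primes $p>y$.
Then $v_i$ is a $k$th power in $\Z_p^\times$ for $p\leq y$, whence
$\chi_f(v_i)=1$.
Thus $n\in\mathcal N$ unless a prime $p>y$ from $\mathcal E$ divides some
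$n+h_i$. This excludes at most $T/(2q)+O(T/\log T)$ of the $T/q+O(1)$
members $n\leq T$ of the class.
\end{proof}

Let $\n$ be a random integer in $(X,X^2]$ that takes the value $n$ with
probability proportional to $1/n$, and put
$C_X(f_0,f_1,f_2)=\E\prod_if_i(\n+h_i)$.

\begin{proposition}\label{prop:triple}
For every $\eps>0$ there are arbitrarily large $X$ such that
$|C_X(f_0,f_1,f_2)|\leq\eps$ for all
$(f_0,f_1,f_2)\in\F^3\setminus\F_0^3$.
\end{proposition}

For these $X$, orthogonality gives
$$\PP(\n+h_0,\n+h_1,\n+h_2\in A)
  \geq\Big(\frac{|\F_0|}{|\F|}\Big)^3\,\PP(\n\in\mathcal N)-\eps.$$
By Lemma \ref{lem:pretentious} and partial summation, the right hand side is
positive when $\eps$ is small and $X$ is large.
So Theorem \ref{thm:local-global} follows from the proposition.

\begin{proof}[Proof of Proposition \ref{prop:triple}, given
Theorem \ref{thm:fourier}]
Write $F=f_0f_1f_2$.
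By \cite[Theorem 1.1(ii)]{TT1} we have $C_X\to0$, unless there is a
Dirichlet character $\chi$ such that
$\sum_{p\leq y}(1-\operatorname{Re}F(p)\overline{\chi(p)})/p=o(\log\log y)$.
We consider only the triples for which such a $\chi$ exists.
Let $\mathcal E$ be the set of primes at which $F\neq\chi$ for one of them.
All functions involved take finitely many values, so
$\sum_{p\in\mathcal E,\,p\leq y}1/p=o(\log\log y)$.

Let $\nu>0$ be small and put $\kappa=1/\log(1/\nu)$.
In this proof implied constants do not depend on $\nu$.
There are arbitrarily large $y$ for which
\begin{equation}\label{eq:few-exceptions}
\sum_{p\in\mathcal E,\ y^\nu<p\leq y}\frac1p\leq1,
\end{equation}
and we take $X=\exp(y^2)$ for such a $y$.

Consider the integers $m$ with $y^\nu\leq2^m\leq y/2$, and put
$\ell_m=(2h_2+1)2^m$.
Let $W_m$ be the list of the classes of $\n+1,\dots,\n+\ell_m$ modulo $A$.
Let $Y_m$ be the list of the residues of $\n$ modulo the primes $p\sim2^m$,
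and $Y_{<m}$ the same for the primes $p\leq2^m$.
These variables take $e^{O(y)}$ values.
Translating $\n$ by $\ell_m$ changes its law by $O(y/X)$ in total variation,
and so changes their entropies by $o(1)$.
Splitting $W_{m+1}$ into two halves, we obtain
$$\HH(W_{m+1}|Y_{<m+1})\leq2\HH(W_m|Y_{<m+1})+o(1)
  =2\HH(W_m|Y_{<m})-2I_m+o(1),$$
where $I_m$ is the mutual information of $W_m$ and $Y_m$ given $Y_{<m}$.
Since $\HH(W_m)\ll2^m$, it follows that $\sum_mI_m/2^m\ll1$.
On the other hand $\sum_m1/m\gg1/\kappa$.
In view of \eqref{eq:few-exceptions} we may therefore choose $P=2^m$ such
that, if $N\asymp2^m/m$ is the number of primes $p\sim P$, then
$I_m\ll\kappa N$ and only $O(\kappa N)$ of these primes lie in $\mathcal E$.

The random variable
$$\Xi=\frac1{P^2}\sum_{p\sim P}\overline{F(p)}\log p\sum_{j\leq P}
  (p1_{p\mid\n+j}-1)\prod_if_i(\n+j+h_ip)$$
is a function of $W_m$ and $Y_m$.
If $W_m$ is held fixed and $Y_m$ is uniformly distributed, then $\Xi$ is a
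sum of $N$ independent terms of mean zero and size $O(1/N)$.
In that case $\exp(t\operatorname{Re}\Xi)$ has mean at most $\exp(O(t^2/N))$
for all real $t$, by Hoeffding's lemma.
The true law of $Y_m$, given $W_m$ and $Y_{<m}$, has average
Kullback--Leibler divergence $I_m+o(1)$ from the uniform law.
The Donsker--Varadhan inequality thus gives
$t\,\E\operatorname{Re}\Xi\leq I_m+o(1)+O(t^2/N)$, and likewise for the
imaginary part. Hence $\E\,\Xi\ll\sqrt\kappa$.
By multiplicativity and the choice of the law of $\n$,
$$\E\,p1_{p\mid\n+j}\prod_if_i(\n+j+h_ip)=F(p)C_X+o(1).$$
Writing $\Lambda(d)$ for the von Mangoldt function, we conclude that
\begin{equation}\label{eq:decoupled}
C_X=\E\,\frac1{P^2}\sum_{P<d\leq2P}\Lambda(d)\overline{\chi(d)}
  \sum_{j\leq P}\prod_if_i(\n+j+h_id)+O(\sqrt\kappa).
\end{equation}

Put $\Lambda_z(d)=\prod_{p<z}\frac p{p-1}1_{p\nmid d}$.
By \cite[Theorem 1.4]{TT2}, a quantitative form of a theorem of Green and
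Tao \cite{GT}, there is $c>0$ such that
$\|\Lambda-\Lambda_z\|_{U^3[P]}\ll z^{-c}+o(1)$ as $P\to\infty$, for each
$z\geq2$.
The four linear forms $d$ and $j+h_id$ are pairwise independent and the $f_i$
are bounded.
So three applications of Cauchy's inequality (the generalised von Neumann
theorem) allow us to replace $\Lambda$ by $\Lambda_z$ in
\eqref{eq:decoupled}, with an error $O(\kappa)$ if $z$ is large in terms of
$\kappa$.
The weight $\Lambda_z\overline\chi$ is periodic.
After replacing $1_{(P,2P]}$ by a trapezoid, at a further cost $O(\kappa)$,
the whole weight in $d$ is a superposition of phases $e(\theta d)$ of total
mass $O_\kappa(1)$.

For finitely supported $F_0,F_1,F_2$ and each $i$ one has
$$\Big|\sum_{j,d}e(\theta d)\prod_{l}F_l(j+h_ld)\Big|
  \leq\|\widehat F_i\|_\infty\prod_{l\neq i}\|F_l\|_{\ell^2}.$$
Indeed, the sum is the mean of $\prod_l\widehat F_l(\xi_l)$ over a coset of
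the group $\{\xi\in\T^3:\sum\xi_l=\sum h_l\xi_l=0\}$, and this group
projects onto each coordinate.
We take $F_l$ to be $f_l(\n+\cdot)$, restricted to $[1,P]$ for $l=0$ and to
$[1,\ell_m]$ otherwise, and choose $i$ such that $f_i$ is not pretentious.
Since $(\log X)^{\nu/2}\leq P\leq(\log X)^{1/2}$, Theorem \ref{thm:fourier}
gives $\E\|\widehat F_i\|_\infty=o(P)$.
Therefore $C_X\ll\sqrt\kappa$ for large $y$, and it remains to take $\nu$
small.
\end{proof}

\section{An inverse theorem for local frequencies}\label{s:inverse}
In this section $Q$ is large and $N$ is the number of primes $p\sim Q$.
Fractions whose exact denominators are distinct primes $p,q\sim Q$ are at
least $1/(pq)$ apart. This has two consequences.
\begin{itemize}
\item[(a)] If $p,q\sim Q$ are distinct and
$\|p\gamma\|,\|q\gamma\|\leq\xi<1/(4Q)$, then $\|\gamma\|\leq\xi/Q$.
\item[(b)] Given $\gamma\in\T$, there is at most one $q\sim Q$ such that
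$\gamma$ is within $Q^{-3}$ of a fraction of exact denominator $q$.
\end{itemize}

\subsection*{Popular lifts}
Let $0<\eta\leq Q^{-5}$.
Consider a finite family of \emph{items} $a$, each carrying a prime
$p_a\sim Q$ and a frequency $\alpha_a\in\T$.
A \emph{lift} of $a$ is one of the $p_a$ solutions $\beta\in\T$ of
$p_a\beta=\alpha_a$.
An ordered pair $(a,b)$ is \emph{compatible} if $p_a\neq p_b$ and
$\|p_b\alpha_a-p_a\alpha_b\|\leq Q\eta$.
As $\beta$ runs over the lifts of $a$, the point $p_b\beta-\alpha_b$ runs
over all solutions $\gamma$ of $p_a\gamma=p_b\alpha_a-p_a\alpha_b$.
So a compatible pair determines a unique lift $\beta_{ab}$ of $a$ with
$\|p_b\beta_{ab}-\alpha_b\|\leq\eta$.

\begin{lemma}\label{lem:four-cycles}
Fix $M\geq1$ and $\eps>0$. There is $\theta>0$ such that the following holds
for large $Q$. If each prime is carried by at most $M$ items, then for all
but $\eps N^2$ compatible pairs $(a,b)$ there are at least $\theta N$ items
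$a'$ with $\|p_{a'}\beta_{ab}-\alpha_{a'}\|\leq4\eta$.
\end{lemma}
\begin{proof}
It suffices to find one such pair in any set $E$ of at least $\eps N^2$
compatible pairs.
By Cauchy's inequality there are at least $\eps^4M^{-4}N^4$ quadruples with
$(a,b),(a,b'),(a',b),(a',b')\in E$, and all but $O(N^3)$ of them involve
four distinct primes.
For such a quadruple put $\gamma=p_{a'}\alpha_a-p_a\alpha_{a'}$ and
$\gamma'=p_{a'}\beta_{ab}-\alpha_{a'}$.
Then $\|p_b\gamma\|,\|p_{b'}\gamma\|\leq4Q^2\eta$, so that
$\|\gamma\|\leq4Q\eta$ by (a).
Next, $p_a\gamma'=\gamma$ and $\|p_b\gamma'\|\leq3Q\eta$, so that
$\|\gamma'\|\leq4\eta$.
Some triple $(a,b,b')$ occurs with at least $\frac12\eps^4M^{-7}N$ items
$a'$.
\end{proof}

\subsection*{Mixing}
The next lemma is a variant of the mixing lemmas in \cite{MRT2,walsh2}.

\begin{lemma}\label{lem:mixing}
There are absolute constants $K_0,c>0$ with the following property.
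Fix $R\geq1$. Let $(\log Z)^{K_0}\leq Q\leq Z$, let $1\leq b\leq Z^3$, and
let $B,B'\subset(\Z\cap[Z/R,RZ])\times(\Z/b\Z)^\times$.
The number of $(x,a)\in B$, $(y,a')\in B'$ and $p,q\sim Q$ with $(pq,b)=1$,
$|qx-py|\leq10Q$ and $pa\equiv qa'\pmod b$ is
$$\ll N^2\Big(\frac{|B||B'|}{Z\varphi(b)}+Q^{-c}\sqrt{|B||B'|}\Big).$$
\end{lemma}
\begin{proof}
The inequality implies $|\log(qx/py)|\leq10R/Z$.
We majorise this condition by a Fej\'er kernel and detect the congruence by
characters. The count is then
$$\ll\frac1{Z\varphi(b)}\sum_{\chi\bmod b}\int_{-Z}^Z
  \Big|\sum_{p\sim Q}\chi(p)p^{-it}\Big|^2|B(\chi,t)B'(\chi,t)|\,dt,$$
where $B(\chi,t)=\sum_{(x,a)\in B}\chi(a)x^{it}$.
By \eqref{eq:zero-free} and the explicit formula, the sum over $p$ is
$$\ll1_{\chi=\chi_0}\frac N{1+|t|}+Q^\vartheta\log^2Z.$$
The last term is at most $NQ^{-c/2}$ for suitable $K_0$ and $c$.
For the contribution of the first term we use $|B(\chi_0,t)|\leq|B|$.
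For that of the second we use Cauchy's inequality and the bound
$\sum_\chi\int_{-Z}^Z|B(\chi,t)|^2\,dt\ll\varphi(b)Z|B|$, which follows from
orthogonality and the mean value theorem for Dirichlet polynomials.
\end{proof}

\subsection*{The inverse theorem}
Fix $R\geq1$.
A \emph{configuration} consists of a set $S\subset\Z\cap[Z/R,RZ]$,
frequencies $\alpha_x\in\T$ for $x\in S$, and a precision
$0<\eta\leq Q^{-5}$.
Its \emph{edges} are the quadruples $(x,y,p,q)$ with $x,y\in S$ and distinct
$p,q\sim Q$ such that
\begin{equation}\label{eq:edge}
|qx-py|\leq2Q\quad\text{and}\quad\|p\alpha_x-q\alpha_y\|\leq Q\eta.
\end{equation}

\begin{proposition}\label{prop:inverse}
There is an absolute constant $K$ with the following property.
Fix $R\geq K$ and $\delta>0$. Let $Z$ be large and
$(\log Z)^K\leq Q\leq(\log Z)^R$.
If a configuration has at least $\delta ZN^2$ edges, then there are
$\rho\in\QQ$ and a real number $\tau\ll\eta Z^2$ such that
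$$\|\alpha_x-\rho-\tau/x\|\ll\eta$$
for $\gg Z$ elements $x\in S$.
\end{proposition}

We take $K\geq\max(2K_0,10)$.
For $B,B'\subset S$ put $\mu(B)=|B|/Z$, and let $\ed(B,B')$ be the number of
edges with $x\in B$ and $y\in B'$, divided by $ZN^2$.
This is symmetric in $B$ and $B'$, and we abbreviate $\ed(B)=\ed(B,B)$.
Given $x,p,q$ there are at most four choices of $y$.
Together with Lemma \ref{lem:mixing} for $b=1$, this gives
\begin{equation}\label{eq:upper}
\ed(B,S)\leq4\mu(B),\quad
\ed(B,B')\leq C_*\Big(\mu(B)\mu(B')+Q^{-c}\sqrt{\mu(B)\mu(B')}\Big),
\end{equation}
where $C_*\geq1$ depends only on $R$.
Call the configuration \emph{$\gamma$-connected} if $\mu(S)\geq\gamma$ and
\begin{equation}\label{eq:connected}
\ed(B,S\setminus B)\geq\gamma\,\mu(B)\mu(S\setminus B)
\quad\text{for all }B\subset S.
\end{equation}
In that case $\gg_\gamma N^2$ edges start at each point of $S$.

\begin{lemma}\label{lem:lift}
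There is an absolute constant $c_1>0$ with the following property.
Fix $\gamma>0$, and let $Z,Q$ be as in Proposition \ref{prop:inverse}.
For every $\gamma$-connected configuration there are a prime $r\sim Q$ and
frequencies $\beta_x$ with $r\beta_x=\alpha_x$, such that
$\|p\beta_x-q\beta_y\|\leq Q\eta/r$ for all but $O(Q^{-c_1}ZN^2)$ edges
$(x,y,p,q)$.
\end{lemma}
\begin{proof}
Regard each pair $(x,r)$ with $x\in S$ and $r\sim Q$ as an item with prime
$r$ and frequency $\alpha_x$. For a lift $\beta$ of $(x,r)$ put
$$\Sigma_C(x,r,\beta)=\{(y,s):y\in S,\ s\sim Q,\ |sy-rx|\leq CQ,\
  \|s\beta-\alpha_y\|\leq C\eta\}.$$
Say that $\beta$ is \emph{$(C,\theta)$-popular} if this set has at least
$\theta N$ elements.
In Steps 2 and 3, $C\geq1$ is fixed and $\eps,\theta\in[N^{-1/10},1]$ are
arbitrary.

\emph{Step 1. There is $\theta_0\gg1$ such that $\gg ZN$ pairs $(x,r)$ have
a $(4,\theta_0)$-popular lift.}
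Sort the edges $(x,y,p,q)$ according to $i=\lfloor qx/Q\rfloor$, which takes
$O(Z)$ values.
Each edge gives a compatible pair $(x,q),(y,p)$ among the items $(u,s)$ with
$|su-iQ|<3Q$.
Apply Lemma \ref{lem:four-cycles} for each $i$, with $M=6$ and a small
constant $\eps$.
Since $\ed(S)\gg1$, for at least half of the edges the item $(x,q)$ has a
$(4,\theta_0)$-popular lift. Each item arises from $O(N)$ edges.

\emph{Step 2. Only $O(Z/\theta^2)$ pairs $(x,r)$ have two
$(C,\theta)$-popular lifts.}
Two such lifts $\beta,\beta'$ differ by $j/r$ with $r\nmid j$.
If $(y,s)\in\Sigma_C(x,r,\beta)$ and $(y',s')\in\Sigma_C(x,r,\beta')$, with
$s,s'\neq r$, then
$$s'\alpha_y-s\alpha_{y'}=ss'j/r+O(Q\eta).$$
By (b) the quadruple $(y,s,y',s')$ determines $r$, and it then determines
$x$ up to $O(1)$ choices.
There are $O(ZN^2)$ quadruples with $|sy-s'y'|\leq2CQ$, and each pair
$(x,r)$ accounts for $\gg\theta^2N^2$ of them.

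\emph{Step 3. Popular lifts propagate along edges.}
Let $(x,x',p,q)$ be an edge, let $r\neq q$, and let $\beta$ be a lift of
$(x,r)$.
There is a unique lift $\beta'$ of $(x',r)$ with
$\|p\beta-q\beta'\|\leq Q\eta/r$, which we call the \emph{transport} of
$\beta$.
We claim that there is a constant $C'\geq C$ such that, for all but
$O(\eps ZN^3)$ choices of the edge and of $r$, we have $r\neq q$ and the
transport of every $(C,\theta)$-popular lift is
$(C',\eps\theta)$-popular.

The choices with $r=q$ number $O(ZN^2)$.
Call a prime $s$ \emph{useful} for $\beta$ if there is an edge $(y,y',p,q)$,
with the same $p$ and $q$, such that $(y,s)\in\Sigma_{8C}(x,r,\beta)$.
Fix $p$, $q$ and $i$.
Let $\mathcal B$ be the set of pairs $(x,r)$ with $\lfloor rx/Q\rfloor=i$
for which some edge $(x,x',p,q)$ exists and some $(C,\theta)$-popular lift
$\beta_{x,r}$ has fewer than $2\eps\theta N$ useful primes.
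Choose a maximal subfamily of $\mathcal B$ whose lifts are more than
$2C\eta/Q$ apart.
By (a), the sets $\Sigma_C$ of two of its members have only $O(1)$ elements
in common.
These sets have size at least $\theta N$ and lie in a set of size $O(N)$, so
the subfamily has $O(1/\theta)$ members.
Attach each member of $\mathcal B$ to a member of the subfamily whose lift
is within $2C\eta/Q$ of its own.
If $(x,r)$ and $(y,s)$ are attached to the same member, then
$(y,s)\in\Sigma_{8C}(x,r,\beta_{x,r})$, and so $s$ is useful for
$\beta_{x,r}$.
Hence $|\mathcal B|\ll\theta^{-1}\cdot\eps\theta N=\eps N$.
Summing over $p,q,i$, we see that outside $O(\eps ZN^3)$ choices every
$(C,\theta)$-popular lift has at least $2\eps\theta N$ useful primes.

Let $s$ be useful for $\beta$, with $y,y'$ as above, and put
$\xi=s\beta'-\alpha_{y'}$. The identities
\begin{align*}
p(sy'-rx')&=s(py'-qy)+q(sy-rx)+r(qx-px'),\\
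q\xi&=s(q\beta'-p\beta)+p(s\beta-\alpha_y)+(p\alpha_y-q\alpha_{y'})
\end{align*}
show that $|sy'-rx'|\leq C'Q$ and $\|\xi-j/q\|\leq C'\eta$ for some integer
$j$ and a suitable constant $C'$.
If $q\mid j$, then $(y',s)\in\Sigma_{C'}(x',r,\beta')$.
If not, then $r\xi=s\alpha_{x'}-r\alpha_{y'}$ is within $Q^{-3}$ of a
fraction of exact denominator $q$.
By (b), each of the $O(ZN^2)$ possible quadruples $(x',r,y',s)$ has this
property for at most one $q$.
So the second case occurs for $O(ZN^3)$ tuples $(x,x',p,q,r,s)$.
It therefore occurs for fewer than $\eps\theta N$ primes $s$, outside
$O(ZN^2/(\eps\theta))=O(\eps ZN^3)$ choices of $(x,x',p,q,r)$.
This proves the claim.

\emph{Step 4. The choice of $r$.}
Let $l$ be a large fixed integer.
Put $\eps_i=1/\log N$ for $i<l$ and $\eps_l=\eps_{l+1}=N^{-1/30}$.
Starting from $C_0=4$ and $\theta_0\leq1$, let $C_{i+1}=C_i'$ and
$\theta_{i+1}=\eps_i\theta_i$. Note that $\theta_{l+2}\geq N^{-1/10}$.
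Given $r$, let $Y_i$ be the set of $x\in S$ such that $(x,r)$ has a
$(C_i,\theta_i)$-popular lift, so that $Y_0\subset Y_1\subset\cdots$.
By Step 1 there is $c_0>0$, independent of $l$, such that
$\mu(Y_0)\geq c_0$ for $\gg N$ primes $r$.
By Markov's inequality we can choose one of them such that the
exceptions in Step 3 with parameters $C_i,\theta_i,\eps_i$ comprise
$O(\eps_iZN^2)$ edges for each $i\leq l+1$, and such that only
$O(ZN^{-4/5})$ points $x$ have two $(C_{l+2},\theta_{l+2})$-popular lifts.

In particular $\ed(Y_i,S\setminus Y_{i+1})\ll\eps_i$.
For $i<l$, it follows from \eqref{eq:connected} and \eqref{eq:upper} that
$$\gamma c_0\,\mu(S\setminus Y_l)\leq\ed(Y_i,S\setminus Y_i)
  \leq4\mu(Y_{i+1}\setminus Y_i)+o(1).$$
Summing over $i<l$ gives $\mu(S\setminus Y_l)\leq\gamma c_0/(2C_*)$,
provided that $l$ is large in terms of $\gamma$, $c_0$ and $R$.
Put $B=S\setminus Y_{l+1}$. The same two inequalities give
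$$\gamma c_0\,\mu(B)\leq\ed(B,Y_l)+\ed(B,S\setminus Y_l)
  \leq\tfrac12\gamma c_0\,\mu(B)+O(\eps_l+Q^{-c}).$$
Hence $\mu(B)\ll Q^{-c_1}$ with $c_1=\min(c,1/31)$.

For $x\in Y_{l+1}$ let $\beta_x$ be a $(C_{l+1},\theta_{l+1})$-popular lift
of $(x,r)$, and for $x\in B$ let it be any lift.
For all but $O(Q^{-c_1}ZN^2)$ edges $(x,y,p,q)$, both $\beta_y$ and the
transport of $\beta_x$ are $(C_{l+2},\theta_{l+2})$-popular, and $(y,r)$ has
only one such lift. They are then equal, as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:inverse}]
Increase $K$ so that $K\geq2/c_1$.
For any configuration let $\Gamma$ be the maximum of
$\ed(B)/(\mu(B)+\mu(B)^2)$ over non-empty $B\subset S$.
Initially $\Gamma\geq2\gamma_0$, where $\gamma_0=\delta/(4R^2)$.

Suppose that $\Gamma\geq\gamma_0$, and replace $S$ by a set that attains the
maximum.
By \eqref{eq:upper} we have $\mu(S)\geq\gamma_0/(2C_*)$.
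By maximality, every $B\subset S$ satisfies
$$2\ed(B,S\setminus B)=\ed(S)-\ed(B)-\ed(S\setminus B)
  \geq2\Gamma\mu(B)\mu(S\setminus B).$$
The configuration is thus $\gamma$-connected with $\gamma=\gamma_0/(2C_*)$.
Lemma \ref{lem:lift} produces a new configuration, of precision $\eta/r$, at
the cost of decreasing $\Gamma$ by $O(Q^{-c_1})=O(\log^{-2}Z)$.
We can repeat this $\lceil20\log Z\rceil$ times while keeping
$\Gamma\geq\gamma_0$.
We arrive at a $\gamma$-connected configuration on a subset of the original
set, which we again call $S$.
Its frequencies $\beta_x$ and its precision $\eta^*$ satisfy
$$\Pi\beta_x=\alpha_x,\qquad\eta^*=\eta/\Pi$$
for an integer $\Pi\geq Z^{20}$.
From now on, edges refer to this configuration.

Let $x\in S$ and $l=\lceil\log(2RZ)/\log Q\rceil$.
There are at least $(c_2N^2)^l$ walks along $l$ edges that start at $x$ and
use $2l$ distinct primes $p_1,q_1,\dots,p_l,q_l$, where $c_2\gg1$.
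Put $D=\prod p_i$ and $E=\prod q_i$.
At most $(4l^2)^l$ walks share a value of $D/E$, so there are at least
$Q^l>|S|$ different values.
Hence two walks with $D/E\neq D'/E'$ end at the same point $y$.
By \eqref{eq:edge} we have $\|D\beta_x-E\beta_y\|\leq l(2Q)^l\eta^*$, and
similarly for $D',E'$.
Since $(2Q)^l=Z^{1+o(1)}$, eliminating $\beta_y$ gives
$\|(DE'-D'E)\beta_x\|\leq Z^3\eta^*$. Therefore
$$\beta_x=\rho_x+t_x,\qquad|t_x|\leq Z^3\eta^*,$$
where $\rho_x\in\QQ/\Z$ has denominator at most $Z^3$.
On an edge $\|p\rho_x-q\rho_y\|<Z^{-6}$, and so
\begin{equation}\label{eq:split}
p\rho_x=q\rho_y,\qquad|pt_x-qt_y|\leq Q\eta^*.
\end{equation}

Let $s$ be any prime.
Only $O(N)$ edges at a point involve $s$, so by \eqref{eq:connected} the
other edges still connect $S$.
They preserve the power of $s$ in the denominator of $\rho_x$.
Thus all the $\rho_x=a_x/b$ have the same exact denominator $b\leq Z^3$.
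Only $o(ZN^2)$ edges have $(pq,b)>1$, so Lemma \ref{lem:mixing}, applied to
the set of pairs $(x,a_x)$, gives $\ed(S)\ll1/\varphi(b)+o(1)$.
Hence $b\ll1$.

Now put $g(x)=xt_x$.
On an edge, \eqref{eq:edge} and \eqref{eq:split} give
$|g(x)-g(y)|\ll Z\eta^*+|g(y)|/Z$.
Integrating \eqref{eq:connected} over the level sets $B=\{g>t\}$ yields
$$\E_{x,y\in S}|g(x)-g(y)|\ll\frac1{ZN^2}\sum_{\text{edges}}|g(x)-g(y)|
  \ll Z\eta^*+\frac1Z\,\E_{y\in S}|g(y)|.$$
So there is a real number $g_0$ with
\begin{equation}\label{eq:poincare}
\E_{x\in S}|g(x)-g_0|\ll Z\eta^*+|g_0|/Z.
\end{equation}

We claim that $g_0\ll Z^2\eta^*$.
Suppose that $|g_0|>M^2Z^2\eta^*$ for a large constant $M$; the implied
constants in this paragraph do not depend on $M$.
By \eqref{eq:poincare} and \eqref{eq:upper} there is $S'\subset S$ with
$\ed(S')\geq\ed(S)/2$ on which $g(x)=g_0(1+O(1/Z))$.
On $S'$ the numbers $\xi_x=g_0/t_x$ satisfy $\xi_x=x+O(1)$, and on each edge
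inside $S'$ we have
$$|q\xi_x-p\xi_y|=\frac{|g_0|\,|pt_x-qt_y|}{|t_xt_y|}\ll\frac Q{M^2}.$$
The map $x\mapsto x^*=\lfloor M\xi_x\rfloor$ has fibres of size $O(1)$, and
$|qx^*-py^*|\leq10Q$ on these edges.
Lemma \ref{lem:mixing}, with $MZ$, $2R$ and $1$ in place of $Z$, $R$ and
$b$, gives $\ed(S')\ll1/M+Q^{-c}$.
For large $M$ this is a contradiction, which proves the claim.

By \eqref{eq:poincare}, $t_x=g_0/x+O(\eta^*)$ for at least half of the
$x\in S$, and $\rho_x$ is constant on $\gg Z$ of these.
Multiplying by $\Pi$ completes the proof, with $\tau=\Pi g_0$.
\end{proof}

\section{Lengthening the intervals}\label{s:lengthen}
Fix a completely multiplicative function $f$ with $|f|=1$.
Let $X\to\infty$ along a sequence, and let $H$ and $P$ depend on $X$, with
$P\to\infty$ and $P^{100}\leq H\leq\log X$.
Put $Z=X/H$ and $X_j=XP^j$.
We use the inner product $\langle u,v\rangle=\sum_nu(n)\overline{v(n)}/n$
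and its norm $\|\cdot\|_2$, and write $\E_{p\sim P}$ for the average with
weights proportional to $1/p$. Define
$$D_du(n)=\overline{f(d)}u(dn),\qquad
  U_du(m)=f(d)\,d\,1_{d\mid m}u(m/d),\qquad\D=\E_{p\sim P}D_p.$$
The operators $D_d$ and $U_d$ are adjoint, and $D_{p'}$ commutes with $U_p$
for distinct primes $p,p'$. Thus
\begin{equation}\label{eq:commute}
\langle U_pv,U_{p'}v\rangle=\langle D_{p'}v,D_pv\rangle\qquad(p\neq p').
\end{equation}

A \emph{piecewise phase} is a sum of terms $c1_I(n)e(\alpha n)$ with
$|c|\leq1$, in which the intervals $I$, its \emph{pieces}, are disjoint.
For a fixed integer $J\geq1$, let $\E_d$ denote the average over
$d=p_1\cdots p_J$ with independent $p_i\sim P$, and put
$w_J(m)=\E_d\,d1_{d\mid m}$.

\begin{lemma}\label{lem:weight}
Let $Y\geq X^{1/2}$, and let $u$ be a piecewise phase supported on
$m\asymp Y$ with $O(Y/P)$ pieces. Then $\langle w_J-1,u\rangle=o(1)$.
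\end{lemma}
\begin{proof}
We have $w_J(m)\ll(\omega_P(m)\log P)^J$, where $\omega_P(m)$ is the number
of $p\sim P$ dividing $m$.
So $w_J^4$ has mean $O(\log^{4J}P)$ on $m\asymp Y$.
Put $\ell=\lfloor\sqrt P\rfloor$ and $F=w_J-1$.
Only $O(Y/\ell)$ of the intervals $(m,m+\ell]$ contain an endpoint of a
piece, and their contribution is negligible by H\"older's inequality.
It therefore suffices to show that
$$\sup_\alpha\Big|\frac1\ell\sum_{h\leq\ell}F(m+h)e(\alpha h)\Big|^4
  \ll\frac1{\ell^3}
  \sum_{\substack{a_1+a_2=a_3+a_4\\1\leq a_i\leq\ell}}\prod_iF(m+a_i)$$
has mean $o(1)$ over $m\asymp Y$.
The $O(\ell^2)$ quadruples with a repeated entry contribute $o(1)$.
If the $a_i$ are distinct, then no $p\sim P$ divides two of the $m+a_i$.
The mean of a product of some of the $w_J(m+a_i)$ is then, up to
$O((2P)^{4J}/Y)$, the probability that the corresponding independent values
of $d$ are pairwise coprime, which is $1-o(1)$.
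So $\prod_iF(m+a_i)$ has mean $o(1)$.
\end{proof}

For a fixed integer $j\geq-1$, an \emph{atom of level $j$} is a piecewise
phase supported on $n\asymp X_j$ with $O(Z)$ pieces.
It is a \emph{grid atom} if its pieces are of the form $[xL,(x+1)L)$ with
$x\in\N$, where $L=HP^j/R$ for some fixed $R$.
Let $\mathcal V_j$ be the space of sequences, indexed by $X$, of linear
combinations $\sum_i\lambda_iu_i$ with $\sum_i|\lambda_i|\ll1$, where the
$u_i$ are atoms of level $j$ with uniform implied constants.
The number of terms is not restricted.
Taking limits of inner products along a fixed non-principal ultrafilter,
dividing out by the null vectors and completing, we obtain a Hilbert space
$\mathcal H_j$.

Linear combinations of boundedly many grid atoms on a common grid are dense
in $\mathcal H_j$.
Indeed, sampling $M$ of the $u_i$ at random introduces an error
$O(M^{-1/2})$, and deleting the grid intervals that contain an endpoint of a
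piece introduces an error $O(R^{-1/2})$.

For $j\geq0$ the operator $\D$ maps $\mathcal V_j$ to $\mathcal V_{j-1}$.
If $u\in\mathcal V_j$, then $|u|^2\in\mathcal V_j$, and so
Lemma \ref{lem:weight} gives
$$\|\D u\|_2^2\leq\E_{p\sim P}\|D_pu\|_2^2=\langle w_1,|u|^2\rangle
  =\|u\|_2^2+o(1).$$
Thus $\D$ induces contractions $\mathcal H_j\to\mathcal H_{j-1}$.
We write $\D^*$ for their adjoints.

\begin{lemma}\label{lem:normal}
If $j\geq0$ and $v\in\mathcal H_j$, then $\|\D v\|_2\leq\|\D^*v\|_2$.
\end{lemma}
\begin{proof}
By density and homogeneity we may assume that $v$ is a sum of $M$ grid atoms
with pieces of length $L$.
Fix $\eps>0$, and let $N$ be the number of primes $p\sim P$.
Cover the supports of the $U_pv$ by $O(Z)$ disjoint intervals $I$ of length
$PL$.
Since $I/p$ meets at most two grid intervals, on $I$ we have
\begin{equation}\label{eq:all-lifts}
U_pv(m)=\sum_{a:\,p_a=p}c_a1_{I_a}(m)
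  \sum_{\beta:\,p\beta=\alpha_a}e(\beta m).
\end{equation}
Here $|c_a|\leq1$, each $I_a$ is a subinterval of $I$, and each prime is
carried by at most $2M$ items $a$.

Apply Lemma \ref{lem:four-cycles} to these items, with $Q=P$ and
$\eta=P^{-10}$, to obtain $\theta>0$.
Call a lift $\beta$ popular if $\|p_b\beta-\alpha_b\|\leq4\eta$ for at least
$\theta N$ items $b$.
An item $b$ with $p_b\neq p_a$ satisfies this inequality for at most one
lift of $a$, so $a$ has $O_\eps(1)$ popular lifts.
Let $V_p$ be the function obtained by keeping only the popular lifts in
\eqref{eq:all-lifts}, for every $I$.
Then $V=\E_{p\sim P}V_p$ belongs to $\mathcal V_{j+1}$.

Let $p\neq p'$, and expand $\langle U_pv,U_{p'}v\rangle$ by
\eqref{eq:all-lifts}.
Lifts $\beta,\beta'$ of items $a,b$ belonging to $I$ contribute
$O(\min(|I|,\|\beta-\beta'\|^{-1})/X_{j+1})$.
For given $a$ and $b$, the pairs with $\|\beta-\beta'\|>\eta/(4P)$
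contribute in absolute value a total of
$O(P^{13}/X_{j+1})=o(|I|/X_{j+1})$.
If $\|\beta-\beta'\|\leq\eta/(4P)$, then $(a,b)$ is compatible,
$\beta=\beta_{ab}$ and $\beta'=\beta_{ba}$.
For each $I$, both of these lifts are popular apart from at most
$2\eps N^2$ pairs $(a,b)$.
It follows that the averages over $p\neq p'$ of
$$\langle U_pv,U_{p'}v\rangle,\qquad\langle U_pv,V_{p'}\rangle,\qquad
  \langle V_p,V_{p'}\rangle$$
agree up to $O(\eps)+o(1)$, with an implied constant independent of $\eps$.
The diagonal terms $\|D_pv\|_2^2$, $\langle v,D_pV_p\rangle$ and
$\|V_p\|_2^2$ are $O_\eps(1)$ and have total weight $O(1/N)$.
By \eqref{eq:commute}, we obtain in the limit
$$\|\D v\|_2^2=\langle v,\D V\rangle+O(\eps)=\|V\|_2^2+O(\eps).$$
Since $|\langle v,\D V\rangle|\leq\|\D^*v\|_2\|V\|_2$, the lemma follows on
letting $\eps\to0$.
\end{proof}

\begin{proposition}\label{prop:lengthen}
Let $G:\N\to\C$ depend on $X$, with $|G|\leq1$.
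Suppose that $|\langle G,\D\Phi\rangle|\gg1$ for an atom $\Phi$ of level
$0$. Fix $J\geq1$.
Then, along a subsequence, there are a grid atom $\Psi$ of level $J-1$ and
numbers $c_d\in[0,1]$ such that
$|\E_d\,c_d\langle G,D_d\Psi\rangle|\gg1$.
\end{proposition}
\begin{proof}
Fix a Lipschitz function $\phi:(0,\infty)\to[0,1]$ of compact support such
that $\phi(n/X_{-1})=1$ on the support of $\D\Phi$, and put
$G_0(n)=G(n)\phi(n/X_{-1})$.
As $\|G_0\|_2\ll1$, pairing with $G_0$ is represented by a vector
$g_{-1}\in\mathcal H_{-1}$.
Put $g_j=\D^*g_{j-1}$ for $j\geq0$. By hypothesis $g_0\neq0$.
Lemma \ref{lem:normal} gives
$$\|g_j\|_2^2=\langle g_{j-1},\D g_j\rangle
  \leq\|g_{j-1}\|_2\|g_{j+1}\|_2\qquad(j\geq0),$$
so no $g_j$ vanishes.
Hence some grid atom $\Psi$ of level $J-1$ is not orthogonal to $g_{J-1}$.
This means that $|\E_d\langle G_0,D_d\Psi\rangle|\gg1$ along a subsequence.

Split $\Psi$ into $O(1/\eps)$ grid atoms with disjoint supports, each
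contained in an interval of the form $[Y,(1+\eps)Y]$.
For each of them replace $\phi(n/X_{-1})$ by $c_d=\phi(Y/(dX_{-1}))$.
The total error is $O(\eps)$.
If $\eps$ is a small enough constant, one of the parts is as required.
\end{proof}

\section{The Fourier uniformity estimate}\label{s:fourier}
We now prove Theorem \ref{thm:fourier}.
If it fails, then for some $\delta>0$ the sum in question is at least
$\delta HX$ along a sequence $X\to\infty$.
We pass to subsequences without further comment.
Restrict $x$ to the best residue class modulo $H$, and choose a suitable
phase on each interval $(x,x+H]$.
This gives a piecewise phase $\Phi$ on $[X,3X]$, with $O(Z)$ pieces for
$Z=X/H$, such that $|\langle f,\Phi\rangle|\geq\delta/4$.

\subsection*{Small primes}
Let $K>1$ be the constant of Proposition \ref{prop:inverse}.
Put $Q_1=(\log X)^K$, and choose $Q_2\asymp Q_1^B$ such that $Q_2/Q_1$ is a
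power of two, where $B$ is a large constant.
Let $\omega(n)$ be the number of primes in $(Q_1,Q_2]$ that divide $n$, and
put $G=f1_{\omega\geq1}$.
By a sieve bound, $\omega(n)=0$ for only $O(X/B)$ integers $n\leq3X$.
So we may fix $B$ such that $|\langle G,\Phi\rangle|\geq\delta/5$.

Let $\mathcal P$ be the set of primes in the dyadic blocks $(P,2P]$ with
$H^\sigma\leq P\leq H^{1/100}$, where $\sigma>0$ is a small constant, and
put $\mathcal L=\sum_{p\in\mathcal P}1/p$.
For $p\in\mathcal P$ we have $G(pn)=f(p)G(n)$.
The Tur\'an--Kubilius inequality therefore gives
$$\langle G,\Phi\rangle=\frac1{\mathcal L}\sum_{p\in\mathcal P}
  \frac1p\langle G,D_p\Phi\rangle+O(\mathcal L^{-1/2}),$$
with an absolute implied constant.
If $\sigma$ is small enough, then one of the blocks satisfies
$|\langle G,\D\Phi\rangle|\geq\delta/6$.
We use this value of $P$ in \S\ref{s:lengthen}.

Since $P\geq(\log X)^{\sigma\nu}$, we can fix $J$ such that
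$P^{J-1}\geq Q_2^6$.
Let $\Psi$ and $c_d$ be given by Proposition \ref{prop:lengthen}, and put
$w(m)=\E_d\,c_d\,d1_{d\mid m}$, so that $0\leq w\leq w_J$.
For every finitely supported $u$ we have
\begin{equation}\label{eq:weighted}
\E_d\,c_d\langle G,D_du\rangle=\langle Gw,u\rangle.
\end{equation}
The pieces of $\Psi$ are intervals $I_x=[xL,(x+1)L)$ with $x\asymp Z$ and
$L\asymp HP^{J-1}$. Write $\alpha_x$ for the frequency on $I_x$.
We rotate the coefficients of $\Psi$ so that each piece makes a non-negative
contribution to $\langle Gw,\Psi\rangle$, and delete the pieces that
contribute less than a small constant multiple of $1/Z$.
If $S$ indexes the remaining pieces, then
\begin{equation}\label{eq:each-piece}
\langle Gw,\Psi\rangle\gg1,\qquad
\langle Gw,\Psi1_{I_x}\rangle\gg1/Z\quad(x\in S).
\end{equation}

\subsection*{Large primes}
Ramar\'e's identity
$$G(m)=\sum_{\substack{m=qn\\Q_1<q\leq Q_2}}\frac{f(q)f(n)}{1+\omega(n)},$$
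in which $q$ is prime, holds unless $q^2\mid m$ for one of these $q$, and
both sides are always bounded by $1$.
Since $w(qn)=w(n)$, the exceptional $m$ contribute $O(1/Q_1)$ to
$\langle Gw,\Psi\rangle$.
Moreover $\sum_{Q_1<q\leq Q_2}1/q\ll1$.
So there is $Q\in[Q_1,Q_2/2]$ such that $\Theta=\E_{q\sim Q}D_q\Psi$
satisfies $\langle w_J,|\Theta|\rangle\gg1$.
By Cauchy's inequality, $\langle w_J,|\Theta|^2\rangle\gg1$.
Now $|\Theta|^2$ is an average of piecewise phases with $O(Z)$ pieces,
supported on $n\asymp ZL/Q$, and $L/Q\geq P$.
Lemma \ref{lem:weight} thus gives $\|\Theta\|_2^2\gg1$.

Let $N$ be the number of primes $q\sim Q$, and expand $\|\Theta\|_2^2$ as an
average over $p,q\sim Q$.
The terms with $p=q$ contribute $O(1/N)$.
If there is an $n$ with $pn\in I_x$ and $qn\in I_y$, then $|qx-py|\leq2Q$.
There are $O(ZN^2)$ such quadruples $(x,y,p,q)$, and each contributes
$$\ll\frac1{ZN^2}\min\Big(1,\frac Q{L\|p\alpha_x-q\alpha_y\|}\Big).$$
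Take $\eta=C/L$ with a large constant $C$, and note that $\eta\leq Q^{-5}$.
Then the configuration given by $S$, $(\alpha_x)$ and $\eta$ has $\gg ZN^2$
edges.
By Proposition \ref{prop:inverse} there are $\rho\in\QQ$ and
$\tau\ll Z^2/L$ such that
$$\|\alpha_x-\rho-\tau/x\|\ll1/L$$
on a set $S'\subset S$ of size $\gg Z$.

\subsection*{The contradiction}
Let $\Psi'$ be the restriction of $\Psi$ to the pieces with $x\in S'$, and
put $T=2\pi\tau L$, so that $T\ll X^2$.
On $I_x$ we have $\tau L/m=\tau/x+O(1/L)$. Consequently
$$\Psi'(m)=m^{iT}e(\rho m)\psi(m),$$
where $|\psi|\leq1$ and $|\psi(m)-\psi(m')|\ll|m-m'|/L$ whenever $m,m'$ lie
in the same grid interval.
By \eqref{eq:each-piece} and \eqref{eq:weighted}, there is $d\asymp P^J$
with $|\langle G,D_d\Psi'\rangle|\gg1$.
The pieces of $D_d\Psi'$ have length $L/d\asymp H/P$, which tends to
infinity.
Hence there is $Y\asymp X/P$ such that, for every fixed $H_1\geq10$ and all
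large $X$,
\begin{equation}\label{eq:fixed-frequency}
\int_0^Y\Big|\sum_{x\leq n\leq x+H_1}G(n)n^{-iT}e(-\rho dn)\Big|\,dx
  \gg H_1Y,
\end{equation}
with an implied constant independent of $H_1$.

The frequency in \eqref{eq:fixed-frequency} no longer depends on $x$, so we
may appeal to \cite[Theorem 1.7]{MRT1}. Put
$$\mathbb D(g,g';Y)^2=\sum_{p\leq Y}
  \frac{1-\operatorname{Re}g(p)\overline{g'(p)}}p.$$
That theorem states that, for multiplicative $g$ with $|g|\leq1$ and
$Y\geq H_1\geq10$,
$$\sup_\alpha\frac1{H_1Y}\int_0^Y
  \Big|\sum_{x\leq n\leq x+H_1}g(n)e(\alpha n)\Big|\,dx
  \ll e^{-M/20}+\frac{\log\log H_1}{\log H_1}+\frac1{(\log Y)^{1/700}}.$$
Here $M$ is the infimum of $\mathbb D(g,\chi n^{it};Y)^2$ over $|t|\leq Y$
and over characters $\chi$ of modulus at most
$\min(\log^5H_1,\log^{1/125}Y)$.

We apply it to $fn^{-iT}$ and $f1_{\omega=0}n^{-iT}$, whose difference is
$Gn^{-iT}$ and whose values of $M$ differ by $O(1)$.
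It remains to check that, for each fixed $\chi$,
$$\inf_{|t|\leq Y^3}\mathbb D(f,\chi n^{it};Y)\to\infty.$$
Suppose instead that $\mathbb D(f,\chi n^{it};Y)\ll1$ along a subsequence,
with $|t|\leq Y^3$, and let $m$ be a common multiple of the orders of $f$
and $\chi$.
The triangle inequality for $\mathbb D$ gives
$\mathbb D(1,n^{imt};Y)\ll1$, that is,
$|\zeta(1+1/\log Y+imt)|\gg\log Y$.
The Vinogradov--Korobov bound and the behaviour of $\zeta$ near its pole
force $t\ll1/\log Y$.
But then $\mathbb D(f,\chi;Y)\ll1$ for arbitrarily large $Y$, and $f$ is
pretentious, contrary to our assumption.

Thus $M\to\infty$ for each fixed $H_1$.
Taking $H_1$ large now contradicts \eqref{eq:fixed-frequency}.
This proves Theorem \ref{thm:fourier}, and with it
Theorems \ref{thm:local-global} and \ref{thm:main}.

\end{document}
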